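# Parallel (1+ε)-Shortest Paths and Transshipment with Work Independent of ε

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $G=(V,E,w)$ be a connected undirected graph with $n$ vertices, $m$ edges and polynomially bounded positive integer weights. Let $n^{-O(1)}\le\varepsilon\le1$. We consider two problems:

- **SSSP:** find a $(1+\varepsilon)$-approximate single-source shortest path tree.
- **Transshipment:** given polynomially bounded integer demands, find a flow that meets them at cost at most $(1+\varepsilon)\mathrm{OPT}$.

The notation $\tilde O$ hides polylogarithmic factors, and $\hat O$ hides $n^{o(1)}$ factors.

**Previous work.** Li [Li20] and Andoni, Stein and Zhong [ASZ20] gave randomized algorithms with near-linear work and polylogarithmic depth for constant $\varepsilon$. Rozhoň, Grunau, Haeupler, Zuzic and Li [RGHZL22] solved both problems deterministically in $\tilde O(m/\varepsilon^2)$ work. Their depth, with the dependence on $\varepsilon$ made explicit, is $\tilde O(\varepsilon^{-2})$. The best known dependence on $\varepsilon$ is due to Grunau, Kyng and Zuzic [GKZ25], who solve transshipment deterministically in $\tilde O(m/\varepsilon)$ work and $\tilde O(1/\varepsilon)$ depth.

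Exact algorithms avoid the factor $1/\varepsilon$, but their depth is a fixed power of $n$:

- SSSP takes $\tilde O(m)$ work and $n^{1/2+o(1)}$ depth [RHMGZ23, CF23], with smaller exponents on denser graphs [ABPS26, HLMT26].
- Minimum-cost flow takes $\tilde O(m+n^{1.5})$ work and $\tilde O(\sqrt n)$ depth [BGJV25].
- The $m^{1+o(1)}$-time flow algorithms [CKL+22, BCK+24] are sequential.

We remove $\varepsilon$ from the work and keep the depth polynomial in $1/\varepsilon$.

**Theorem 1.** SSSP and transshipment can both be solved on a PRAM within each of the following bounds. Here $\Delta$ is the weighted diameter, and the randomized algorithms succeed with high probability.

| | Work | Depth | |
|---|---|---|---|
| (a) | $\hat O(m)$ | $\hat O(\varepsilon^{-4})$ | deterministic |
| (b) | $\hat O(m)$ | $\hat O(\varepsilon^{-3})$ | randomized |
| (c) | $\hat O(m+n/\varepsilon)$ | $\hat O(1/\varepsilon)$ | randomized |
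| (d) | $\hat O(m)$ | $\hat O(\Delta/\varepsilon)$ | deterministic |

To my knowledge, (a) and (b) are the first algorithms with almost-optimal work for every $\varepsilon$ and depth $n^{o(1)}\mathrm{poly}(1/\varepsilon)$. Up to $n^{o(1)}$ factors, they save a factor $\varepsilon^{-2}$ in work over [RGHZL22] and $\varepsilon^{-1}$ over [GKZ25]. Part (c) keeps the depth of [GKZ25] and saves a factor $\min(m/n,1/\varepsilon)$ in work.

The overhead is $n^{o(1)}$ rather than polylogarithmic, so the gain is for small $\varepsilon$, such as $\varepsilon=n^{-\Omega(1)}$. I do not obtain $\hat O(m)$ work and $\hat O(1/\varepsilon)$ depth simultaneously on all sparse graphs.

**Method.** We minimize a dual potential that is logarithmic on slack arcs and exponential on tight arcs. The logarithmic part limits the total number of flow updates to $\hat O(m)$, as in the $\ell_1$ interior point methods [CKL+22, BCK+24]. The exponential part allows steps of a fixed minimum size, as in matrix scaling [CMTV17], and this limits the number of rounds. As in [BCK+24], the steps come from a dynamic tree cut sparsifier. Section 7 constructs a deterministic parallel one.

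## 2. Tools

We assume that $n$ is large and that arithmetic, including $\exp$, has unit cost. We use parallel sorting, prefix sums and batched search trees without comment. A number is *moderate* if it lies in $[n^{-O(1)},n^{O(1)}]$.

For a flow $y$, $\operatorname{div}y$ is inflow minus outflow. The *transport cost* of a demand is its optimal transshipment cost. We write $\nabla_e\psi$ for the difference of $\psi$ across $e$.

We use the following published results. All but (T6) are deterministic, and (T1)–(T3) take near-linear work and polylogarithmic depth.

**(T1)** [GKZ25, RGHZL22] For moderate lengths and a demand $g$ of transport cost $t$, one can find a flow of cost at most $2t$ and a 1-Lipschitz $\psi$ with $\langle g,\psi\rangle\ge t/2$. One can also find a 2-approximate shortest path tree.

**(T2)** [RGHZL22, Theorem 1.3] A single-source flow can be turned into a flow supported on a tree, with the same demands and no larger cost.

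**(T3)** [RGHZL22, §2, neighborhood covers at all scales] For some $\rho=\mathrm{polylog}\,n$, one can find clusters $C\subseteq V$ with centers $o_C\in C$ and moderate numbers $D_C$ such that:
- any two vertices of $C$ are within distance $D_C/2$;
- each vertex lies in at most $\rho$ clusters;
- each ball of radius $r\ge1$ lies in a cluster with $D_C\le\rho r$.

**(T4)** [She13] Given an $\alpha$-congestion approximator, any demand can be routed with at most twice the optimal congestion in $\tilde O(\alpha^2)$ iterations. An iteration consists of coordinatewise operations, sums, and products with the incidence matrix, the approximator and their transposes. A final residual is routed on a maximum spanning tree.

**(T5)** [CS20] Let $\varphi_0=2^{-O(\sqrt{\log n\log\log n})}$. From a simple graph with $m'\le n^{O(1)}$ edges one can remove at most $m'/\log^3n$ edges so that every remaining component has conductance at least $\varphi_0$. This takes $m'\varphi_0^{-O(1)}$ work and $\varphi_0^{-O(1)}$ depth.

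**(T6)** [HJLSW25, Theorem 1.1] Take an undirected graph with polynomially bounded nonnegative integer capacities and costs, and a cost budget. A $(1+1/\log n)$-approximate maximum $s$–$t$ flow within the budget can be found in almost-linear work and $\hat O(1)$ depth.

Section 7 proves the next theorem.

**Theorem 2.** There are $\alpha=n^{o(1)}$, $h_T=o(\log n)$ and a deterministic data structure as follows. Its input is a polynomial-size multigraph $H$ with moderate capacities $u$, undergoing batches of edge insertions and deletions. It explicitly maintains a rooted forest $T$ of height at most $h_T$ in which the vertices of $H$ are leaves. The edge above a node $X$ has a capacity $u_X$, and:

- **(F1)** Every function $\psi$ on the nodes satisfies $\sum_{e\in H}u_e|\nabla_e\psi|\le\sum_Xu_X|\nabla_X\psi|$.
- **(F2)** Every $S\subseteq V(H)$ extends to a cut of $T$ of capacity at most $\alpha\,u(\partial S)$.

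It also stores a potential $\phi$, which can be queried. A *move* adds a number $s$ to $\phi$ on the subtree of a non-root node $X$ and has *size* $u_X|s|$. The *drift* of an edge $e$ is the absolute change of $\nabla_e\phi$ since its insertion. For a fixed $\theta>0$:

- **(F3)** After each batch of moves, the structure reports a set of edges. Unreported edges have drift at most $\theta/u_e$. Reported edges have drift at least $\theta/(3u_e)$, and the user must delete and reinsert them.

Each batch has depth $\hat O(1)$. The total work is $\hat O(\#\text{operations}+\mathcal V/\theta)$, where $\mathcal V$ is the total size of the moves.

We record three consequences. First, (F1) and (F3) bound the number of reports by $3\mathcal V/\theta$. Second, applying (F1) to the indicator of a subtree gives $u(\partial X)\le u_X$, so every forest edge between the ends of $e$ has capacity at least $u_e$.

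Third, write $g(X)$ for the sum of $g$ over the vertices below $X$. Suppose $H$ is connected, $g$ sums to zero, and $|g(X)|\le\kappa u_X$ for all $X$. By (F2), $|g(S)|\le\alpha\kappa\,u(\partial S)$ for all $S$. The subtrees therefore form an $\alpha$-congestion approximator, and (T4) gives:

- **(F4)** A flow $f$ with $\operatorname{div}f=-g$ and $|f|\le2\alpha\kappa u$ can be found in $\hat O(|H|)$ work and $\hat O(1)$ depth.

## 3. Reduction to an improvement problem

An *instance* is a digraph on $V$ whose arcs have costs $c$, capacities $U$ and lengths $\lambda$. It contains both orientations of every edge of $G$, with $c=\lambda=w$ and $U=\infty$. It has $O(m)$ further arcs, none a loop. On these, $|c|$, $U$ and $\lambda$ are polynomially bounded, and $\lambda$ is at least the distance in $G$ between the ends. Let
$$\Gamma=\max\{-\langle c+\varepsilon\lambda,x\rangle:\ x\text{ a circulation},\ 0\le x\le U\}.$$

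**Proposition 3.** Let $\xi$ be moderate. Within each of the bounds (a)–(d), one can find a circulation $0\le y\le U$ whose *gain* $-\langle c,y\rangle$ is at least $\max(0,\Gamma/(16\rho)-\xi)$.

*Proof of Theorem 1 from Proposition 3.* Take $\xi$ sufficiently small.

*Transshipment.* Start with a 2-approximate flow $f\ge0$. For each arc $a$, add its reverse with capacity $f_a$, cost $-w_a$ and length $w_a$. An optimal flow together with the reverse of $f$ is a circulation, so $\Gamma\ge w(f)-(1+3\varepsilon)\mathrm{OPT}$. Adding $y$ to $f$ preserves the demands and lowers the cost by the gain. After $O(\rho\log n)$ repetitions, $w(f)\le(1+4\varepsilon)\mathrm{OPT}$. Rescale $\varepsilon$.

*SSSP.* Let $d$ be the distance from the source $s$. Suppose we have a tree with distances $t(v)\le(1+\sigma)d(v)$, where $\varepsilon<\sigma\le1$. It suffices to improve $\sigma$ to $0.9\sigma$ with $\tilde O(1)$ calls. Set
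$$I=\lceil\log_2n\rceil+1,\qquad\varepsilon'=\sigma/(30I),\qquad q_i=1-\sigma/10-3i\varepsilon'.$$
Call $v\ne s$ *done* once some tree found has distance less than $q_0t(v)$ to $v$. Let $n_i$ count the vertices that are not done and have $d(v)<q_it(v)$.

In stage $i=0,\dots,I-1$, repeat the following $1920\rho I$ times. Give each $v\neq s$ that is not done an arc to $s$ with capacity $1/t(v)$, cost $-q_it(v)$ and length $t(v)$. Apply Proposition 3 with accuracy $\varepsilon'$, and let $y_v$ be the flow on the arc of $v$. Round the flow on $G$ to a tree $R$ by (T2).

Shortest paths to the vertices counted by $n_{i+1}$ show that $\Gamma\ge\varepsilon'n_{i+1}$. Hence
$$\sum_vy_v\big(q_it(v)-d_R(v)\big)\ge\varepsilon'n_{i+1}/(32\rho).$$
Each term is at most $\sigma$. Each positive term belongs to a vertex that is counted by $n_i$ and now becomes done. So one call lowers $n_i$ by at least $n_{i+1}/(960\rho I)$. At the end of the stage, $n_{i+1}$ is therefore at most half the value of $n_i$ at its start.

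Finally $n_I=0$. Every vertex is then done or has $t(v)\le d(v)/(1-\sigma/5)$. In both cases some tree approximates $d(v)$ within $1+0.9\sigma$. Let each vertex take its parent from the tree in which its distance is least. The result is a tree at least as good as each of them. ∎

## 4. The potential

We now prove Proposition 3. Discard the arcs whose capacity is below a sufficiently small $n^{-O(1)}$. By cycle decomposition, this lowers $\Gamma$ by at most $\xi$. Put $\delta=\varepsilon/(\rho\log^2n)$. For every cluster $C$ and $v\in C\setminus\{o_C\}$, define *star arcs* between $v$ and $o_C$ in both directions, with cost and length $D_C$ and infinite capacity.

A *network* is a digraph with at most $N\le n^{O(1)}$ arcs, each of whose nodes lies over a vertex of $G$. Every arc has a moderate *tolerance* $\tau_a$ and is of one of three kinds:

- a copy of an instance arc, with at most $\rho$ copies of each;
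- a copy of a star arc;
- a *link*, which joins two nodes over the same vertex and has cost 0 and infinite capacity.

Some opposite pairs of star copies or links are designated *roads*. A road has a moderate length $D$, and its arcs have cost at most $D$ and tolerance at most $\delta D$. The ends of every arc must be connected by roads.

For node potentials $\Pi$, let $z_a=\Pi(\mathrm{head})-\Pi(\mathrm{tail})-c_a$. Fix a polynomial $Z$ that exceeds all $|z_a|$ whenever $\Pi$ is 2-Lipschitz on roads. Fix $\Lambda=\Theta(\log n)$ with $\Lambda\ge\ln(1+Z/\tau_a)$ for all $a$ and $e^\Lambda>1+200N\Lambda$. The network is *faithful* if it has a feasible circulation $x^\circ$ with $-\langle c+\Lambda\tau,x^\circ\rangle\ge\Gamma$.

For a parameter $M$, put $\mu=M/(100N\Lambda)$ and
$$x_a(z)=\begin{cases}\min\{U_a,\ \mu/(\tau_a-z)\}&z\le0,\\ \min\{U_a,\ (\mu/\tau_a)e^{z/\tau_a}\}&z\ge0,\end{cases}\qquad\Phi_a=\int_{-Z}^{\max(z_a,-Z)}x_a(z)\,dz.$$
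Let $\Phi=\sum_a\Phi_a$, and write $x_a$ for $x_a(z_a)$.

**Lemma 4.**
1. If $|z'-z|\le t\max(\tau_a,\mu/x_a(z))$ with $t\le\frac12$, then $|x_a(z')-x_a(z)|\le2t\,x_a(z)$.
2. We have $z_a^-x_a\le\mu$, $\ \tau_ax_a\le\mu+\Phi_a$, and $\Phi_a\le\mu\Lambda+z_a^+x_a$.
3. If $\Phi\le2M$, then $\Pi$ is 2-Lipschitz on roads. If the network is also faithful, then $\Gamma\le2M$.

*Proof.* Part 1 holds because $\ln x_a$ is $(1/\tau_a)$-Lipschitz and $\mu/x_a$ is 1-Lipschitz. Part 2 follows from $x_a(z)\le\mu/(\tau_a+|z|)$ for $z\le0$ and from $0\le\tau_ax_a'\le x_a$.

For part 3, suppose $z_a>\Lambda\tau_a$. Then $x_a(\Lambda\tau_a)=U_a$, since otherwise $\Phi_a\ge\mu(e^\Lambda-1)>2M$. So $U_a$ is finite and $\Phi_a\ge U_a(z_a-\Lambda\tau_a)$. In particular, road arcs have $z_a\le\Lambda\tau_a\le D$, which gives the Lipschitz bound. Also $-\langle c+\Lambda\tau,x^\circ\rangle=\langle z-\Lambda\tau,x^\circ\rangle\le\Phi$. ∎

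A *phase* starts with $\Phi\le2M$ and moves $\Pi$ along segments on which $\Phi$ decreases. It must end with a flow $y$ such that
$$x/2\le y\le2x,\qquad\operatorname{div}y\text{ has transport cost at most }M/20\text{ on roads}.\tag{1}$$
By Lemma 4, $|z_a|<Z$ throughout a phase. So the derivative of $\Phi$ is $\sum_ax_a\dot z_a$, and all $x_a$ are moderate when $M$ is.

**Lemma 5.** On a faithful network, $O(\log n)$ phases and one call to (T1) prove Proposition 3.

*Proof.* Start with $\Pi=0$ and a large polynomial $M$, so that $\Phi\le2M$. If a phase ends with $\Phi\le M$, halve $M$ and $\mu$, which cannot increase $\Phi$. If $M<\xi$, then $\Gamma\le2\xi$ and we return 0.

Otherwise some phase ends with $\Phi>M$. By Lemma 4 and (1),
$$-\langle c,y\rangle=\langle z,y\rangle-\langle\Pi,\operatorname{div}y\rangle\ge\tfrac12(\Phi-N\mu\Lambda)-2N\mu-M/10\ge0.37M.$$
Project $y$ to $V$, and drop the flow on links and star arcs. The resulting imbalance has transport cost in $G$ at most half of the sum of $M/20$ and the cost of the dropped flow. Repair it with (T1). This gives a circulation of gain at least $M/4\ge\Gamma/8$ that is bounded by $2\rho U$. Divide it by $2\rho$. ∎

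Both implementations of a phase store $\tilde x_a$, the value of $x_a$ when $a$ was last *refreshed*. The arcs are kept as edges in the structure of Theorem 2, with $\theta=\eta\mu$ for some $\eta=n^{-o(1)}$. The capacity $u_a$ depends on $\tilde x_a$. Refreshing an arc recomputes $\tilde x_a$ and $u_a$ and reinserts the edge. We refresh all arcs at the start of a phase, and the reported arcs after every batch of moves.

## 5. Almost-linear work: parts (a), (b) and (d)

### 5.1 The network

We combine hitting sets [UY91], distance scales [KS97] and detours through large clusters [Coh00]. Let $K=\lceil\delta^{-2}\rceil$. Choose *terminals* and a hop bound $h$ as follows.

- For (a), the terminals are the centers of the clusters with at least $K$ vertices, and $h=4K\lceil1/\delta\rceil$.
- For (b), the terminals are $\lfloor n/K\rfloor$ random vertices, and $h=\Theta(K\log n)$.

In both cases there are at most $\rho n/K$ terminals.

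For each cluster $C$, create a *cell*. It has a node $(v,C)$ for every $v\in C$, and a copy of every instance or star arc with both ends in $C$. These copies have tolerance $\tau_C=\delta D_C/h$.

Each terminal $t$ is also a node. It is joined to each $(t,C)$ by two opposite links of tolerance $\delta D_C$. The roads are the links and each cell's own star, all with length $D_C$. We take
$$N=\#\text{arcs}+\#\text{links}/\delta^2=\tilde O(m).$$

**Lemma 6.** The network is faithful, with high probability in case (b).

*Proof.* Decompose a circulation attaining $\Gamma$ into $O(m)$ simple cycles. We lift a cycle of length $\ell$ to a closed walk whose $(c+\Lambda\tau)$-cost exceeds the cycle's cost by at most $\varepsilon\ell$. The walk uses one copy of each arc of the cycle, so capacities are respected.

A walk of length $r$ with at most $h$ arcs lies in a cluster with $D_C\le\rho r$. Its copy in that cell, together with two links, has total tolerance at most $3\delta\rho r$. This handles cycles with at most $h$ arcs, which need no links.

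In case (b), with high probability every longer cycle splits at terminals into pieces of at most $h$ arcs.

In case (a), cut a longer cycle into blocks of $h/4$ arcs, the last one up to twice as long. Each block contains $K$ consecutive arcs whose length $r$ is at most $\delta$ times the length of the block. The ball of radius $r$ about their first vertex $v$ has at least $K$ vertices. So $v$ lies in a cluster $C$ with $D_C\le\rho r$ whose center is a terminal. Insert the detour $v\to o_C\to v$ on star arcs. The detours cost at most $2\rho\delta\ell\le\ell$ in total, and they split the walk at terminals into pieces of at most $h$ arcs.

In both cases, lift each piece to a cell and join the pieces by links. The excess cost is at most $2\rho\delta\ell+6\Lambda\rho\delta\ell\le\varepsilon\ell$. ∎

For (d), use a single cell $C=V$ with $D_C\le\rho\Delta$, no terminals, and $h=D_C$. Every tolerance is then $\delta$, so the network is faithful.

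### 5.2 A phase

Write the potentials as
$$\Pi(v,C)=\phi(v,C)-\phi(o_C,C)+\pi(C),\qquad\Pi(t)=\pi(t).$$
In terms of $\phi$, a link between $t$ and $(t,C)$ acts as an arc between $(o_C,C)$ and $(t,C)$. In terms of $\pi$, it acts as an arc between $t$ and $C$.

Let $H_C$ be the cell together with its links, read in the first way and with loops ignored. Let $g$ be the divergence of $\tilde x$ in these graphs. It sums to zero in each cell. The *coarse graph* consists of the links read in the second way, with lengths $D_C$. Let $g'$ be the divergence of $\tilde x$ there.

Keep each $H_C$ in its own copy of Theorem 2, with
$$\kappa=\frac1{1000\,\alpha\,2^{h_T}},\qquad\eta=\frac\kappa8,\qquad u_a=\begin{cases}\tilde x_a&\text{for copies},\\\delta\tilde x_a+\mu/(\delta^2D_C)&\text{for links.}\end{cases}$$
Let $\sigma_a=\max(\tau_C,\mu/u_a)$ for copies and $\sigma_a=\delta^2D_C$ for links. Since $h\ge1/\delta$ whenever there are links, all arcs have $\sigma_a\ge\max(\tau_C,\mu/u_a)$.

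Between steps, (F3) keeps $z_a$ within $\eta\sigma_a$ of its value at the last refresh. Every step below changes $z_a$ by at most $\eta\sigma_a$. By Lemma 4(1), $|x_a-\tilde x_a|$ is then at most $4\eta\tilde x_a$ on copies and $4\eta\delta\tilde x_a$ on links. With Lemma 4(2), we get at all times
$$|x_a-\tilde x_a|\le4\eta u_a,\qquad\sum_{\text{links}}u_aD_C=\sum_{\text{links}}(\tau_a\tilde x_a+\mu/\delta^2)\le7M.\tag{2}$$

Call a non-root forest node $X$ *active* if $|g(X)|>\kappa u_X$. Let $A_C$ be the sum of $|g(X)|$ over the active nodes of cell $C$, and let $A=\sum_CD_CA_C$. We maintain all $g(X)$, the active nodes and $A$, at $\hat O(1)$ work per refresh or forest change. The phase repeats the following two steps.

**Fine step.** While $A>\kappa M$, simultaneously move every active $X$ by $-\operatorname{sign}(g(X))\,s_X$, where
$$s_X=\frac{\eta}{2h_T}\max(\tau_C,\mu/u_X).$$

**Coarse step.** Apply (T1) to $g'$, on each component of the coarse graph, to get $\psi$. If $\langle g',\psi\rangle\le M/100$, stop. Otherwise subtract $\eta\delta^2\psi$ from $\pi$ and refresh all links.

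*Fine steps.* The forest path of an arc $a$ has at most $2h_T$ edges, each of capacity at least $u_a$. So $z_a$ changes by at most $\eta\sigma_a$. By (2) and (F1), the derivative of $\Phi$ along the step is at most
$$-\sum_X|g(X)|s_X+4\eta\sum_Xu_Xs_X\le-\tfrac12\sum_X|g(X)|s_X,$$
where the sums are over active nodes.

Since $s_X\ge\eta\delta D_C/(2h_Th)$, the decrease is at least $\eta\delta\kappa M/(4h_Th)$. So there are $\hat O(h/\delta)$ fine steps.

The decrease is also at least $\frac\kappa2\sum_Xu_Xs_X$, so $\mathcal V\le4M/\kappa$. Each move has size at least $\eta\mu/(2h_T)$. The number of moves and the quantity $\mathcal V/\theta$ are therefore both $\hat O(M/\mu)=\hat O(N)$.

*Coarse steps.* A coarse step changes only links, each by at most $\eta\delta^2D_C$. By (2), the derivative of $\Phi$ along it is at most
$$-\eta\delta^2(M/100-28\eta M)\le-\eta\delta^2M/200.$$
So there are $\hat O(\delta^{-2})$ coarse steps. Each costs $\hat O(\#\text{links})$ work, which is $\hat O(N)$ in total.

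*The flow $y$.* When the loop stops, $A\le\kappa M$ and $g'$ has transport cost at most $M/50$.

In each cell, modify $g$ into $g_1$ by processing the tree level by level from the bottom, with $u_X=0$ at the root. If $|g_1(X)|>\kappa u_X$, reduce it to $\kappa u_X$. To do so, distribute the reduction proportionally among the children whose sums have the same sign, and continue recursively. No descendant's sum grows in absolute value.

The total reduction on one level is at most $A_C$ plus all earlier reductions. So in the end $|g_1(X)|\le\kappa u_X$ everywhere, and $\|g-g_1\|_1\le2^{h_T+1}A_C$ on cell $C$.

By (F4), find $f$ with $\operatorname{div}f=-g_1$ and $|f|\le2\alpha\kappa u$. Put $y=\tilde x+f$ on copies and $y=\tilde x$ on links. Then $x/2\le y\le2x$. The divergence of $y$ in the network has three parts: $g-g_1$, the omitted part of $f$ on links, and $g'$ placed on centers and terminals. By (2), its transport cost is at most
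$$2^{h_T+1}\kappa M+14\alpha\kappa M+M/50\le M/20.$$
This proves (1).

A phase thus takes $\hat O(m)$ work and $\hat O(h/\delta)$ depth. The three choices of $h$ give (a), (b) and (d).

## 6. Depth $\hat O(1/\varepsilon)$: part (c)

We first extract dual solutions from the primal algorithm (T6).

**Lemma 7.** Consider a connected graph of size $\hat O(n)$ with two kinds of edges: *pipes* with moderate capacities $u$, and uncapacitated *roads* with moderate lengths. Let $g$ be a polynomially bounded demand whose support is connected by roads, and let $\beta$ be moderate. For some $\gamma_2=n^{o(1)}$, a randomized algorithm with $\hat O(n)$ work and $\hat O(1)$ depth finds one of the following:

1. a routing of $g$ that respects the pipe capacities and costs at most $\beta$ on roads;
2. a function $\psi$, 1-Lipschitz on roads, with $\gamma_2\langle g,\psi\rangle\ge\beta+\sum_{\text{pipes}}u_e|\nabla_e\psi|$.

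*Proof.* For pipe lengths $\ell\ge0$, call $(\ell,q,b)$ *feasible* if $g$ has a routing with pipe congestion at most $q$ and total cost at most $b$. We first build an oracle that either correctly declares $(\ell,q,b)$ infeasible or returns a routing for $(\ell,\gamma_1q,\gamma_1b)$, where $\gamma_1=2^{O(\log n/\log\log n)}$.

Attach a super-source and a super-sink with capacities given by $g$, and apply (T6) after scaling and rounding. If the triple is feasible, the norm of the unrouted demand shrinks by a factor $\Omega(\log n)$. Moreover, the difference between a feasible routing and the computed flow routes the remainder within $(\ell,2q,2b)$. Repeat $O(\log n/\log\log n)$ times, doubling $q$ and $b$, and declare infeasibility if the norm ever fails to shrink. Route the negligible last remainder on roads.

Call the oracle on $(0,1/\gamma_1,\beta/\gamma_1)$. If it returns a routing, we have outcome 1. Otherwise we have an infeasible triple.

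Let $Q=2^{\log n/\sqrt{\log\log n}}$. Given an infeasible $(\ell,q,b)$, we find $\ell'$ with $\sum u_e\ell'_e=4b/q$ such that $(\ell+\ell',Qq,b/\gamma_1)$ is infeasible. Keep weights on the $P$ pipes, initially 1, and let $p$ be their normalization to sum 1. Try $\ell'_e=4bp_e/(qu_e)$. If the oracle returns a routing $f$, then
$$f\text{ has }\ell\text{-cost at most }b,\qquad|f_e|/u_e\le\gamma_1Qq,\qquad\textstyle\sum_ep_e|f_e|/u_e\le q/4.$$
Multiply each weight by $1+|f_e|/(\gamma_1Qqu_e)$ and try again.

Suppose $I=\lceil4\gamma_1Q\ln(2P)\rceil$ tries all return routings. The total weight is at most $Pe^{I/(4\gamma_1Q)}$, which also shows that all $\ell'_e$ are moderate. Since $1+t\ge2^t$ on $[0,1]$, the average routing has congestion at most $q/(2\ln2)<q$. This contradicts infeasibility, so some try is declared infeasible.

After $J=O(\sqrt{\log\log n})$ such stages, every allowed pipe flow exceeds $\|g\|_1$. The uncapacitated transport cost of $g$ under the final lengths therefore exceeds $\beta/\gamma_1^{J+1}$, while $\sum u_e\ell_e\le8\beta$. Now (T1) gives outcome 2 with $\gamma_2=18\gamma_1^{J+1}$. ∎

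For (c), the network consists of the instance and all star arcs, on the node set $V$, with $\tau_a=\delta\lambda_a$. It is faithful. The roads are the $\tilde O(n)$ star edges. We keep the whole network in one copy of Theorem 2, with
$$\phi=\Pi,\qquad u=\tilde x,\qquad g=\operatorname{div}\tilde x,\qquad\kappa=1/(100\alpha),\qquad\eta=\kappa/(8\gamma_2).$$

In each round, apply Lemma 7 with $\beta=M/20$. The pipes are the at most $nh_T$ forest edges on root paths of vertices, with capacities $\kappa u_X$.

In outcome 1, $g=g_1+g_2$, where $|g_1(X)|\le\kappa u_X$ and $g_2$ has transport cost at most $M/20$. Cancelling $g_1$ by (F4) gives a flow satisfying (1), and the phase ends.

In outcome 2, subtract $s\psi$ from $\phi$, where $s=\eta\delta/(2\rho)$. Up to an irrelevant constant, this is one move per pipe, of total size $sW$ with $W=\sum u_X|\nabla_X\psi|$. By (T3), $|\nabla_a\psi|\le2\rho\lambda_a$, so $z_a$ changes by at most $\eta\tau_a$. As before, $|x-\tilde x|\le4\eta u$ throughout. By (F1), the derivative of $\Phi$ is at most
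$$-s\big(\langle g,\psi\rangle-4\eta W\big)\le-\frac s{2\gamma_2}\,(M/20+\kappa W).$$
So there are $\hat O(1/\varepsilon)$ rounds, each with $\hat O(n)$ work apart from refreshes. Also $\mathcal V=\hat O(M)$, so the refreshes cost $\hat O(m)$ in total. This proves (c).

## 7. Proof of Theorem 2

The architecture follows the sequential structure of [BCK+24]. It consists of an expander decomposition that only refines [HKPW23], a boundary-linked hierarchy [GRST21], and batched insertions. Our pruning draws on trimming [SW19, CMPS25] and on the multilevel schedule of [NSW17].

In §7.1–7.3, $X$ is the vertex set of an unweighted multigraph. It has integer weights $\nu(v)\ge\max(1,\deg v)$ with polynomial total. We write $e(S,S')$ for the number of edges between two sets, and $\|\chi\|$ for the sum of a nonnegative integer function $\chi$.

### 7.1 Local diffusion

**Lemma 8.** Given $\chi$ and positive integers $c,k$, one can find $P\subseteq X$ and $\chi'$ such that
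$$5\nu(P)\le\|\chi\|,\qquad c\,e(P,X\setminus P)\le\chi(P),\qquad\|\chi'\|\le\|\chi\|/k,$$
and, for all $S\subseteq X\setminus P$,
$$\chi(S)+c\,e(S,P)\le c\,e(S,X\setminus(P\cup S))+6\nu(S)+\chi'(S).\tag{3}$$
One also gets an acyclic integral flow $F$ with $|F|\le c$. Its load $l=\chi+\operatorname{div}F$ is nonnegative and satisfies $\sum_v(l(v)-6\nu(v))^+\le\chi(P)+\|\chi'\|$. The depth is $\mathrm{poly}(ck\log n)$, and the work is $\|\chi\|$ times that.

*Proof.* Keep integer labels $0\le p(v)\le R=Jc$, initially zero, where $J=\Theta(ck\log n)$. The flow from $v$ to $v'$ on an edge is $p(v)-p(v')$, clipped to $[-c,c]$. In each iteration, every $v$ raises its label by $(\lfloor l(v)/\nu(v)\rfloor-5)^+$, stopping at $R$.

Raising $p(v)$ by one lowers $l(v)$ by at most $\nu(v)$ and lowers no other load. So $l\ge0$, and $p(v)>0$ implies $l(v)\ge5\nu(v)$. The support of $p$ therefore has weight at most $\|\chi\|/5$, and an iteration touches $O(\|\chi\|)$ vertices and edges.

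Consider the excess $(l(v)-6\nu(v))^+$ of a vertex with $p(v)<R$. It is at most $\nu(v)$ times the rise of its label, except in the one iteration in which the label reaches $R$. There it is at most $\chi(v)+c\nu(v)$. Summed over vertices and iterations, these excesses are at most $2R\|\chi\|$. So within $4kR$ iterations there is one where they total at most $\|\chi\|/(2k)$. Stop there.

Let $P_j=\{p\ge jc\}$. As the total weight is polynomial, some $1\le j<J$ has $\nu(P_j\setminus P_{j+1})\le\nu(P_j)/(ck)$. Take $P=P_j$, which may be empty.

All flow on the boundary of $P$ points outward. A boundary edge carrying less than $c$ has its inner end in $P_j\setminus P_{j+1}$. So the total shortfall from $c$ on the boundary is at most $\nu(P)/k$. The outflow from $P$ is at most $\chi(P)-5\nu(P)$, which gives the cut bound.

For $v\notin P$, let $\chi'(v)$ be its excess plus the shortfall on its edges to $P$. Then $\|\chi'\|\le\|\chi\|/k$. Summing the loads over $S$ gives (3). The last claim follows from $l(P)\le\chi(P)$. ∎

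### 7.2 Defects

We will have a family of *small* subsets of $X$. It is closed under taking subsets and contains at least one of any two disjoint sets. Call $\chi$ a *$c$-defect* of $X$ if
$$12\nu(S)\le c\,e(S,X\setminus S)+\chi(S)\quad\text{for all small }S\subseteq X.$$

**Lemma 9.** From a $c$-defect $\chi$ one can find a set $Q$ and a $16c$-defect of $X\setminus Q$ of norm at most $\|\chi\|/(4k)$, with
$$\nu(Q)\le\|\chi\|/2,\qquad e(Q,X\setminus Q)\le3\nu(Q)/c.$$
The work and depth are as in Lemma 8.

*Proof.* Suppose $\chi_1+\zeta$ is a $c'$-defect, and Lemma 8 with source $\chi_1$ and capacity $c'$ returns $(P,\chi')$. Substituting (3) into the definition shows that $2(\chi'+\zeta)$ is a $4c'$-defect of $X\setminus P$. We use this twice, with $36k$ in place of $k$.

First take the source $\chi$. Then $2\chi'$ is a $4c$-defect of $X\setminus P$, so $12\nu\mathbf 1_P+2\chi'$ is a $4c$-defect of $X$.

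Next take the source $12\nu\mathbf 1_P$, of norm at most $2.4\|\chi\|$, with capacity $4c$. Let the result be $(Q,\chi'')$. Then $2\chi''+4\chi'$ is a $16c$-defect of $X\setminus Q$, of norm at most $8.8\|\chi\|/(36k)$. The bounds on $Q$ come from Lemma 8. ∎

**Lemma 10.** Given $c$, one can find one of the following, in $\mathrm{poly}(c/\varphi_0)$ depth and $\nu(X)$ times that work:

- a cut $P$ with $\nu(X)/768\le\nu(P)\le0.8\nu(X)$ and at most $8\nu(P)/c$ edges;
- a family of small sets and a $c_0$-defect of norm at most $\nu(X)/4$, where $c_0=\Theta(c\log n/\varphi_0)$.

*Proof.* We play the cut-matching game of [KKOV07], as in [CGL+20]. Put $\nu(v)$ tokens on each vertex $v$. We build a graph $W$ on the tokens, adding one matching per round for $r=O(\log n)$ rounds. In each round, apply (T5) to the simple graph underlying $W$.

Suppose no component contains a $47/48$ fraction of the tokens. Then some union $A$ of components has $\nu(X)/48\le|A|\le\nu(X)/2$. At most $r^2\nu(X)/\log^3n\le|A|/400$ edges of $W$ leave $A$.

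Apply Lemma 8 with $k=16$ and eight units of source per token of $A$. If $\nu(P)\ge|A|/16$, return $P$. Otherwise the total load above $6\nu$ is at most $|A|$. Split $F$ into $8|A|$ possibly trivial paths, by pairing units at each vertex and pointer jumping. Assign all but at most $|A|$ of the path ends to tokens, at most six per token. At least $|A|$ paths then end at tokens outside $A$.

Among these, keep one path per start token, and then one per end token. This gives a matching of at least $|A|/48$ pairs across $A$, embedded with congestion $c$. Add it to $W$.

To bound $r$, give each token a distribution on the tokens, initially its own point mass, and let matched tokens average their distributions. Each earlier edge across $A$ carried at most $1/2$ unit of mass in each direction. So at most $|A|/100$ tokens have more than $1/4$ of their mass on the other side. Hence $\Omega(\nu(X))$ of the new pairs are at total variation distance at least $1/2$. By Pinsker's inequality, the total entropy rises by $\Omega(\nu(X))$. It never exceeds $\nu(X)\ln\nu(X)$, so $r=O(\log n)$.

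Thus, unless a cut is returned, some component $Y$ eventually contains a $47/48$ fraction of the tokens. Call $S$ small if it holds at most half of the tokens of $Y$. By the conductance of $Y$ and the embedding, a small $S$ holds at most $(rc/\varphi_0)\,e(S,X\setminus S)$ tokens of $Y$. Let $\chi(v)$ be twelve times the number of tokens of $v$ outside $Y$. ∎

### 7.3 A decomposition that only refines

We maintain a partition of the vertices, starting from a single part. The updates come in batches and are of four kinds:

- delete an edge;
- increase a weight;
- add an isolated vertex to a part;
- insert an edge inside a part, raising the weights of both ends by one.

The algorithm may split parts. When it cuts an edge, it drops that edge and adds $B$ to the weights of both ends. Let $\nu_{\rm tot}$ be the current total weight.

**Lemma 11.** There is $\gamma=2^{O(\sqrt{\log n\log\log n})}$ such that, for every integer $1\le B\le n$, the following can be ensured after each batch:

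1. Every part $X$ and $S\subseteq X$ satisfy $\min(\nu(S),\nu(X\setminus S))\le\gamma B\,e(S,X\setminus S)$.
2. At most $\nu_{\rm tot}/(B\log^2n)$ edges have been cut so far.

The total work is $\nu_{\rm tot}\,\mathrm{poly}(\gamma B)$, and each batch has depth $\mathrm{poly}(\gamma B)$.

*Proof.* Let $k=2^{\lceil\sqrt{\log n}\rceil}$ and $c=72kB$. Let $c_0\ge c$ be as in Lemma 10, and put $c_i=16^ic_0$. Each part keeps a $c_i$-defect $\chi_i$ for $i=0,\dots,L$.

The defects stay valid under two rules. When an edge is deleted or cut, add $c_i$ to $\chi_i$ at its ends. When weight is added, including the weight of a new vertex, add twelve times that weight. New vertices hold no tokens.

Say that $\chi_i$ *overflows* if $\|\chi_i\|\ge k^{L-i}$. Choose $L=O(\sqrt{\log n})$ so that $\chi_0$, which is polynomially bounded, never overflows.

*Repair from $i$.* For $j=i,\dots,L$, apply Lemma 9 to $\chi_{j-1}$ to get $Q$ and a new $\chi_j$. If $\nu(Q)>\nu(X)/2$, abandon the repair and initialize $X$ again. Otherwise split off $Q$ and initialize it.

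The weight added by this cut raises the new $\chi_j$ by at most
$$12B\cdot3\nu(Q)/c\le\|\chi_{j-1}\|/(4k).$$
So $\|\chi_j\|\le\|\chi_{j-1}\|/(2k)$, where $\chi_{j-1}$ is measured before the cut. If $\chi_{i-1}$ did not overflow, each new $\chi_j$ thus has norm below $k^{L-j}/2$. In particular $\chi_L=0$, which gives property 1 with $\gamma=c_L/B$.

*Initialization.* Apply Lemma 10. If it returns a cut, split the part and initialize both sides. Otherwise take its defect as $\chi_0$ and repair from 1. This repair removes weight at most $\nu(X)/4$, so it is never abandoned. Weights shrink by a constant factor in each recursive call, even after the added weight, because $c\gg B$. The recursion therefore has depth $O(\log n)$.

*A batch.* In each affected part, repair from the least overflowing index, if there is one. An overflow caused by this repair is left until the part is next affected.

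*Cut edges.* Every split cuts at most $32/c$ times the weight of its lighter side. The quantity $\sum_X\nu(X)\log_2\nu(X)$ falls by at least that weight in a split, and it rises by $O(\log n)$ per unit of added weight. So $O(\nu_{\rm tot}\log n/c)$ edges are cut, which gives property 2.

*Work.* A repair from $i$ triggered by a batch costs $k^{L-i+1}\mathrm{poly}(\gamma B)$. This includes the initializations it causes, since those sets have weight $O(k^{L-i+1})$. The defect $\chi_i$ has grown by at least $k^{L-i}/2$ since it was last computed. For each $i$, the total growth over all parts is $O(c_L\nu_{\rm tot})$. The work bound follows. ∎

### 7.4 A forest under deletions

Let $B=2^{\lceil\log^{3/4}n\rceil}$.

**Lemma 12.** Let a graph have $N\le n^{O(1)}$ edges and capacity ratio $2^{O(\log^{1.1}n)}$. Under batches of deletions, one can maintain a capacitated forest $F$ of height $d=O(\log^{0.35}n)$, with the vertices as leaves, such that:

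1. Every surviving edge has a path in $F$. The capacity of a forest edge is at least the total capacity of the edges whose paths use it.
2. (F2) holds with $\alpha_0=2^{O(\log^{0.86}n)}$.
3. The root path of any leaf, including its capacities, changes $O(d\log^2n)$ times in total.
4. Isolated vertices have no parent.

The total work is $N\,\mathrm{poly}(B)$, and each batch has depth $\mathrm{poly}(B)$.

*Proof.* Round the capacities up to powers of two, and let $t_j=u_{\max}(2/B)^j$. Let $V_0$ be the set of initially non-isolated vertices. Define a multigraph $H_j$ on $V_j$: an edge $e$ whose ends lie in different nodes of $V_j$ contributes $\lfloor u_e/t_j\rfloor$ copies. Apply Lemma 11 to $H_j$, and let $V_{j+1}$ be its parts. The *volume* of a node is the sum of the initial degrees of the vertices in it.

Process each batch from the bottom level up. When a node splits, its piece of largest volume keeps its identity. The other pieces become new nodes in the same part. Their uncut copies are deleted and reinserted, and copies between pieces are inserted. Every node receives, when created, weight $B$ per unit of volume and $B$ per incident copy that is already cut. Inserted copies add their usual unit weights.

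A new node has at most half the volume of the node it came from. So each vertex changes its level-$j$ ancestor $O(\log n)$ times.

Let $I_j$ count the copies ever present in $H_j$, not counting reinsertions, and let $Z_j$ count those that are cut. Then
$$\nu_{\rm tot}=O(\log n)\,(BN+I_j+BZ_j),$$
and Lemma 11(2) gives $Z_j\le N+I_j/B$. An edge of $H_{j+1}$ either had all its copies cut in $H_j$ or has $u_e<t_j$. So
$$I_{j+1}\le\tfrac B2(Z_j+N)\le BN+I_j/2.$$
By induction, $I_j\le2BN$. This gives the work bound. It also shows that no edge joins two nodes of $V_d$ once $t_d<u_{\min}/(2BN)$. These nodes are the roots.

Give the edge above $v\in V_j$ the capacity $t_j\nu(v)$, rounded up to a power of two. Edges lighter than $t_j$ are covered by the volume term of $\nu(v)$, and the others by their copies. This gives property 1. It also shows that $t_j\nu(v)$ is at least $B$ times the capacity from $v$ to the outside of its part. Weights only grow, so each node's capacity changes $O(\log n)$ times, which gives property 3.

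For property 2, start from $S_0=S$. Let $S_{j+1}$ consist of the parts in which $S_j$ has the majority of the weight. Let $M_j$ be the set of nodes of $V_j$ that disagree with their parent. By Lemma 11(1),
$$t_j\nu(M_j)\le\gamma B\,u(\partial S_j).$$
Hence
$$u(\partial S_{j+1})\le u(\partial S_j)+t_j\nu(M_j)/B\le(1+\gamma)\,u(\partial S_j).$$
The forest cut therefore has capacity $O(dB(1+\gamma)^d)\,u(\partial S)$.

Finally, omit from $F$ the edge above any isolated vertex. This preserves properties 1–3. ∎

### 7.5 Insertions

Let $k'=2^{\lceil\log^{0.9}n\rceil}$, and suppose the graph never has more than $N$ edges. Rebuild whenever more than $N/k'$ edges have been inserted since the last rebuild. The edges present at the last rebuild are *old*, and we keep them in a forest $F$ from Lemma 12. The other edges are *new*.

The *core* consists of the surviving new edges and the edges of $F$ on the root paths of their ends. It has at most $(2d+1)N/k'$ edges. Maintain it recursively. Let $T$ consist of the non-core edges of $F$ together with the recursively maintained forest of the core.

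The core is empty when $N<k'$, so there are $R=O(\log^{0.1}n)$ recursion levels. The capacity ratio grows by a polynomial factor per level, which Lemma 12 allows.

If a node is not isolated in the core, its parent edge in $F$ is a core edge or does not exist. By induction and Lemma 12(4), nodes isolated in the core get no parent from the recursion. So $T$ is a forest, of height $h_T\le dR=o(\log n)$.

Lemma 12(1) gives (F1) for the old edges and $F$. Applying (F1) inductively to the core gives it for $T$. For (F2), extend $S$ to $F$. The resulting cut in the core has capacity at most $\alpha_0u(\partial S)$, and we extend it recursively. Thus $\alpha\le R\alpha_0^R=n^{o(1)}$.

By Lemma 12(3), an insertion causes $O(d\log^2n)$ core updates in total. A forest costs $N\,\mathrm{poly}(B)$ over its lifetime, which we charge to the more than $N/k'$ insertions that triggered its construction. So the amortized work per update is $k'\,\mathrm{poly}(B)\,O(d\log^2n)^R=n^{o(1)}$. This also bounds the number of changes to $T$ and to the forest paths of old edges at all levels. Each batch has depth $\hat O(1)$.

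### 7.6 Potentials and reports

Store $\phi$ as values at the roots and differences on the edges of $T$. A move changes one difference, and a query sums a root path. When $T$ changes, we query the affected nodes first and preserve their potentials. New nodes get potential 0.

Every edge at any recursion level is either in $T$ or is an old edge at some level. In the second case it has a path of at most $2d$ edges in that level's forest $F$. We keep an estimate $p_e$ of $\nabla_e\phi$ for every edge. Put $\theta'=\theta/(3(4d)^R)$.

- On edges of $T$, the estimate is exact.
- An old edge $e$ stores a copy of $p_f$ for each $f$ on its path, and $p_e$ is the signed sum of these copies. A copy is renewed when it differs from $p_f$ by more than $\theta'/u_e$.

Each $f$ keeps the lower and upper limits of its copies in search trees. So the copies that need renewal are found in $\tilde O(1)$ work each. We process the recursion levels from the deepest one up. When the path or status of an edge changes, we recompute its estimate.

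Since $u_f\ge u_e$ along the path of $e$, the scaled error $u_e|p_e-\nabla_e\phi|$ is at most $2d$ times the sum of $\theta'$ and the largest scaled error on the path. By induction it is at most $\theta/3$.

After each batch of moves, report those $e\in H$ for which $p_e$ differs by more than $2\theta/(3u_e)$ from the exact difference at insertion. This gives (F3).

It remains to count renewals. Let $\operatorname{var}$ denote total variation over time. By Lemma 12(1), the copies of $p_f$ are renewed at most $u_f\operatorname{var}(p_f)/\theta'$ times. These renewals add at most $u_f\operatorname{var}(p_f)$ to $\sum_eu_e\operatorname{var}(p_e)$. Moves add $\mathcal V$ to this sum, and each recomputation adds at most $\theta$. By induction over the $R$ levels, the sum is $\hat O(\mathcal V+\theta\cdot\#\text{operations})$. So there are $\hat O(\mathcal V/\theta+\#\text{operations})$ renewals.

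This proves Theorem 2, and with it Theorem 1. ∎
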